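\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cp}{\mathrm{Cp}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\dist}{\mathrm{dist}}

\title{Conjugacy problems for polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that topological conjugacy of polynomial vector fields with integer coefficients is $\Sigma^1_1$-complete, in a fixed dimension and degree. The same holds for topological equivalence on Euclidean space, on the sphere, and near an isolated singular point. The reduction uses a single polynomial family with one parameter. Each value of the parameter determines a countable graph. Two members of the family are conjugate if their graphs are isomorphic, and otherwise they are not even equivalent near infinity. For real parameters, conjugacy is therefore not a Borel relation. A second one-parameter family, on a product of two spheres, realizes the homeomorphism problem for compact subsets of a cube, and so cannot be classified by countable structures.
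\end{abstract}

\section{Introduction}

The qualitative theory of differential equations asks when two equations have the same phase portrait. Smale \cite{Smale} made classification up to topological conjugacy into a program for dynamics. For systems given by finite data this is a decision problem. Its definition quantifies over all homeomorphisms, so the obvious upper bound is $\Sigma^1_1$. One would like to know whether that quantifier can be avoided.

Topological conjugacy is undecidable for cellular automata \cite{JK} and for reversible cellular automata \cite{SaloCA}. By a recent theorem of Salo \cite{Salo}, it is also undecidable in the Brin--Thompson group $2V$, whose elements are the invertible generalized shifts that Moore \cite{Moore} introduced as models of smooth dynamics. These lower bounds are at the level of the halting problem, and both of Salo's papers ask about the gap between that level and $\Sigma^1_1$. Here we answer this question for polynomial differential equations, the class in which the classification problem first arose.

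For these equations the known obstructions are much milder. Arnold \cite{Arnold} showed that the topological classification of singular points cannot be carried out by algebraic conditions on the Taylor coefficients. Ilyashenko \cite{Ilyashenko} showed the same for analytic conditions. Da Costa and Doria \cite{dCD} proved undecidability results for equations written with transcendental functions. Polynomial flows can also simulate Turing machines \cite{GCB,CMP}, which makes questions about individual orbits undecidable.

Much more is known for arbitrary $C^\infty$ diffeomorphisms. Foreman and Gorodetski \cite{FG} proved that their topological conjugacy is not Borel in dimension at least five, and Peng \cite{Peng} proved that it is not classifiable by countable structures. (See \cite{DKKKG} for non-Borelness among minimal Cantor systems.) Those results concern infinite-dimensional spaces of systems, in which one can make infinitely many independent local modifications. We show that both phenomena already occur in polynomial families with one parameter, at the price of a large dimension. In contrast, real algebraic sets of bounded degree in a given space have only finitely many topological types \cite{Hardt}.

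\subsection{Conjugacy relations and the main results}

Let $X,X'$ be smooth vector fields, not necessarily complete, and let $H$ be a homeomorphism between their phase spaces. We call $H$ a \emph{topological conjugacy} if $\gamma\mapsto H\circ\gamma$ is a bijection between their maximal integral curves. We call $H$ a \emph{topological equivalence} if this holds up to an increasing change of time on each curve.

Two fields vanishing at $0\in\R^d$ are \emph{locally equivalent} if their restrictions to some open neighborhoods of $0$ are equivalent by a map fixing $0$. Two fields on $\R^d$ are \emph{equivalent at infinity} if their restrictions to the complements of some compact sets are equivalent by a map $H$ such that $H(y)\to\infty$ if and only if $y\to\infty$. Thus on $\R^d$,
\[
 \text{conjugate}\ \Longrightarrow\ \text{equivalent}\ \Longrightarrow\ \text{equivalent at infinity}.
\]

A \emph{family} $(X_a)_{a\in\R}$ is a polynomial vector field whose coefficients lie in $\Z[a]$. On a product of spheres, a polynomial vector field is a tangent field given by polynomials in the ambient coordinates. A \emph{graph} is a simple undirected graph with vertex set $\Z$.

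\begin{theorem}\label{thm:graphs}
For every sufficiently large $d$ there are a family $(X_a)$ of nowhere vanishing polynomial vector fields on $\R^d$ and graphs $G_a$, $a\in\R$, such that:
\begin{enumerate}
\item if $G_a\cong G_{a'}$, then $X_a$ and $X_{a'}$ are topologically conjugate;
\item if $G_a\not\cong G_{a'}$, then $X_a$ and $X_{a'}$ are not equivalent at infinity;
\item every graph $G$ equals $G_a$ for some $a$ depending continuously on $G$, and from a program for a computable graph $G$ one can compute an integer $a$ with $G_a=G$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
For every sufficiently large $d$, each of the following relations is $\Sigma^1_1$-complete for polynomial vector fields with integer coefficients:
\begin{enumerate}
\item topological conjugacy on $\R^d$;
\item topological equivalence on $\R^d$;
\item topological equivalence on $S^d$;
\item local equivalence at an isolated zero in $\R^d$.
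\end{enumerate}
Each remains $\Sigma^1_1$-complete within one family, with one of the two fields fixed. On the real parameters of that family, the relation is a complete analytic subset of $\R^2$, and so is not Borel.
\end{corollary}

On compact manifolds we can go beyond countable graphs.

\begin{theorem}\label{thm:compacta}
For every $k\geq1$ there are $d$, a family $(T_a)$ on $S^{2k+2}\times S^d$, and a Borel map $K\mapsto a(K)$ from the nonempty compact subsets of $[0,1]^k$ to $\R$, such that the following are equivalent:
\begin{enumerate}
\item $K$ and $K'$ are homeomorphic;
\item $T_{a(K)}$ and $T_{a(K')}$ are topologically conjugate;
\item $T_{a(K)}$ and $T_{a(K')}$ are topologically equivalent;
\item their time-one maps are topologically conjugate.
\end{enumerate}
\end{theorem}

It follows that no Borel assignment of countable groups, graphs or other countable structures gives complete invariants for polynomial vector fields (Corollary~\ref{cor:turbulent}).

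The shape of Theorem~\ref{thm:graphs}, with a strong conjugacy in one case and the failure of a weak one in the other, follows \cite{Salo}. Reading a graph from the pattern of connecting orbits is in the spirit of \cite{FG,Salo}. Defining the integers by trigonometric functions goes back to Richardson \cite{Richardson}, and we use classical extension arguments of Klee \cite{Klee} and Pe\l czy\'nski \cite{Pelczynski}. The main new step is in Section~\ref{sec:fields}. There we construct, from a set defined by a trigonometric equation, a polynomial flow whose conjugacy class depends only on the abstract homeomorphism type of that set.

\section{Preliminaries}\label{sec:prelim}

Throughout, $B$ is a point or a unit sphere in a Euclidean space, with coordinate $\eta$. It is a point everywhere except in the proof of Theorem~\ref{thm:compacta}. A map between subsets of products $B\times\cdots$ \emph{covers} a map $h_0:B\to B$ if its $B$-component is $h_0(\eta)$.

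\subsection{Trigonometric families}

For $x\in\R^n$ write $e(x)=(e^{2\pi ix_1},\ldots,e^{2\pi ix_n})\in\C^n$, and put $\one=e(0)$. A \emph{trigonometric family} is a family of closed sets
\begin{equation}\label{eq:trig}
 Z_a=\{(\eta,x)\in B\times\R^n: F(a,\eta,x,e(x))=0\},\qquad a\in\R,
\end{equation}
where $F(a,\eta,x,w)$ is a polynomial with integer coefficients in $a,\eta,x$ and the real and imaginary parts of $w\in\C^n$. The condition $x_j\in\Z$ is of this form, with $F=|w_j-1|^2$. Products and sums of squares show that trigonometric families are closed under finite unions and intersections.

We use the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Matiyasevich} in the following form: every recursively enumerable subset of $\Z^l$ is a coordinate projection of the set of integer zeros of a polynomial with integer coefficients.

\subsection{Compactification and inversion}\label{sec:compact}

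Let $(V_a)$ be a family on $B\times\R^d$ whose $B$-component is zero, and let $m$ exceed its degree. Identify $\R^d\cup\{\infty\}$ with $S^d=\{(p,p_0):|p|^2+p_0^2=1\}$ by $y=p/(1-p_0)$. In these coordinates $V_a$ reads
\[
 \dot p=(1-p_0)V_a-\langle p,V_a\rangle p,\qquad \dot p_0=(1-p_0)\langle p,V_a\rangle .
\]
Hence $\widehat V_a=(1-p_0)^mV_a$ extends to a family on $B\times S^d$ that vanishes on $B\times\{\infty\}$. Elsewhere it is a positive multiple of $V_a$.

When $B$ is a point, we also use the family
\[
 V_a^{\iota}(y)=|y|^{2m}\,\bigl(|y|^2I-2yy^{T}\bigr)\,V_a\bigl(y/|y|^2\bigr).
\]
It vanishes at $0$, and on $\R^d\setminus\{0\}$ it is a positive multiple of the image of $V_a$ under inversion. So $V_a^\iota$ and $V_{a'}^\iota$ are locally equivalent exactly when $V_a$ and $V_{a'}$ are equivalent at infinity.

\subsection{Constructing homeomorphisms}

The first lemma is Klee's trick \cite{Klee}, with a parameter.

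\begin{lemma}\label{lem:klee}
Let $Z,Z'\subseteq B\times\R^n$ be closed, and let $\kappa:Z\to Z'$ be a homeomorphism covering a homeomorphism $h_0$ of $B$. Then some homeomorphism of $B\times\R^n\times\R^n$ covering $h_0$ sends $(\zeta,0)$ to $(\kappa(\zeta),0)$ for every $\zeta\in Z$.
\end{lemma}

\begin{proof}
By Tietze's theorem, the $\R^n$-components of $\kappa$ and $\kappa^{-1}$ extend to continuous maps $f,g:B\times\R^n\to\R^n$. Apply the homeomorphism $(\eta,x,y)\mapsto(h_0(\eta),x,y+f(\eta,x))$, and then the homeomorphism $(\eta,x,y)\mapsto(\eta,y,x-g(\eta,y))$.
\end{proof}

\begin{lemma}\label{lem:monotone}
Let $L$ be a metric space and let $\theta_\ell$, $\ell\in L$, be increasing bijections of $\R$. Suppose that for each $\ell_0$ there is a dense set of $s\in\R$ for which $\ell\mapsto\theta_\ell(s)$ is continuous at $\ell_0$. Then $(\ell,s)\mapsto(\ell,\theta_\ell(s))$ is a homeomorphism of $L\times\R$.
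\end{lemma}

\begin{proof}
Fix $(\ell_0,s_0)$, and choose $s_1<s_0<s_2$ in the dense set and close to $s_0$. For $\ell$ near $\ell_0$, the map $\theta_\ell$ sends $(s_1,s_2)$ onto an interval with endpoints near $\theta_{\ell_0}(s_1)$ and $\theta_{\ell_0}(s_2)$. This interval is short, and it contains a neighborhood of $\theta_{\ell_0}(s_0)$ independent of $\ell$. So the map is continuous and open.
\end{proof}

\section{Overview}

The fields of Theorem~\ref{thm:graphs} are built in the following stages.
\begin{center}
\begin{tikzpicture}[>=stealth]
\node (G) at (0,0) {$G$};
\node (a) at (1.7,0) {$a$};
\node (S) at (3.4,0) {$S_a$};
\node (Z) at (5.1,0) {$Z_a$};
\node (V) at (6.8,0) {$V_a$};
\node (X) at (8.5,0) {$X_a$};
\draw[->] (G)--(a);
\draw[->] (a)--(S);
\draw[->] (S)--(Z);
\draw[->] (Z)--(V);
\draw[->] (V)--(X);
\end{tikzpicture}
\end{center}
The graph $G$ is stored in the parameter $a$, either in its digits or as the index of a program. The discrete set $S_a$ lists the edges of $G$, each infinitely often. The closed set $Z_a$ consists of one affine subspace for each vertex and one line for each point of $S_a$. Both sets belong to trigonometric families. They are constructed in Section~\ref{sec:sets}.

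The field $V_a$ moves points along a fixed foliation by transcendental curves. It vanishes on two hyperplanes transverse to these curves. On each hyperplane an algebraic subset is marked, by letting a second sheet of zeros touch the hyperplane there. The orbits running from one marked set to the other are parametrized by $Z_a$. This makes $Z_a$ visible in the phase portrait (Section~\ref{sec:obstruction}).

The delicate point is that nothing else should be visible, since a conjugacy must exist for every isomorphism of graphs, however noncomputable. Recurrent behavior would give numerical invariants such as rotation numbers. Orbits that pass close to a zero and then leave would give invariants through their passage times. The field $V_a$ has neither: all rotation takes place along wandering orbits, and no orbit can get past a sheet of zeros. Section~\ref{sec:fields} uses this to turn any homeomorphism $Z_a\to Z_{a'}$ into a conjugacy.

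Finally, $X_a$ is the product of $V_a$ with a fixed field, which replaces the zeros by periodic orbits. For Theorem~\ref{thm:compacta} we omit this step, and instead let a discrete set $Z_a$ accumulate on a copy of $K$ at infinity.

\section{The sets used in the reduction}\label{sec:sets}

\subsection{Reading a set from the parameter}

Let $W_1,W_2,\ldots$ be a standard numbering of the recursively enumerable subsets of $\N=\{0,1,\ldots\}$.

\begin{lemma}\label{lem:code}
Let $j\mapsto c_j$ be a computable injection $\N\to\Z^l$. There is a trigonometric family $S_a\subseteq\R^l\times\R^m$ with the following properties, where $J_a$ is the projection of $S_a$ to $\R^l$.
\begin{enumerate}
\item The set $S_a$ is closed and discrete, $J_a\subseteq\{c_j:j\in\N\}$, and every point of $J_a$ has infinitely many preimages in $S_a$.
\item If $I\subseteq\N$ and $a=\sum_{j\in I}4^{-j-1}$, then $J_a=\{c_j:j\in I\}$.
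\item If $a$ is a positive integer, then $J_a=\{c_j:j\in W_a\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q\subseteq\Z^{l+2}$ be the set of triples $(c_j,p,q)$ of one of two kinds:
\begin{itemize}
\item $q=4^{j+1}$, $0\leq p<q$ and $p\equiv1\pmod 4$;
\item $q=1$, $p\geq1$ and $j\in W_p$.
\end{itemize}
This set is recursively enumerable. So there is a polynomial $\Delta$ such that $(c,p,q)\in Q$ exactly when $\Delta(c,p,q,y)=0$ for some integer vector $y$. Let $S_a$ be the set of tuples $(c,p,q,y,y',r)$ in which every coordinate except $r$ is an integer and
\[
 \Delta(c,p,q,y)=0,\qquad 4(qa-p)^2+r^2=1 .
\]
The other coordinates determine $r$ up to sign, and the integer $y'$ is unconstrained. This gives the first property. Moreover, $c\in J_a$ exactly when some $(c,p,q)\in Q$ satisfies $|qa-p|\leq\frac12$.

Let $a=\sum_{j\in I}4^{-j-1}$. Then $0\leq a\leq\frac13$, so no triple of the second kind applies. The number $4^{j+1}a$ has fractional part at most $\frac13$. Its integer part lies in $[0,4^{j+1})$, and is congruent modulo $4$ to $1$ if $j\in I$ and to $0$ otherwise. This gives the second property.

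Let $a$ be a positive integer. Triples of the first kind have $qa-p\geq1$, and a triple of the second kind applies exactly when $p=a$. This gives the third property.
\end{proof}

\subsection{Graphs}\label{sec:graphs}

Apply Lemma~\ref{lem:code} to an enumeration of the pairs $(u,v)\in\Z^2$ with $u<v$. Let $G_a$ be the graph with edge set $J_a$. The lemma gives the third assertion of Theorem~\ref{thm:graphs}.

We have $S_a\subseteq\R^\nu$ for some $\nu\geq2$. We regard $S_a$ as a subset of $\R^{2\nu}$ by appending $\nu$ zero coordinates. The first two coordinates $(u,v)$ of a point $y\in S_a$ are its \emph{edge}.

For $u\in\Z$ put $o_u=(u,u^2)\in\R^2$. The line $\Lambda_{uv}$ through $o_u$ and $o_v$ has equation $\xi_2=(u+v)\xi_1-uv$. It contains no other point $o_t$, because a line meets a parabola at most twice. Define subsets of $\R^2\times\R^{2\nu}$ by
\[
 \Pi_u=\{o_u\}\times\R^{2\nu},\qquad
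 \Lambda_y=\Lambda_{uv}\times\{y\}\quad\text{for $y\in S_a$ with edge $(u,v)$},
\]
and put
\begin{equation}\label{eq:graphset}
 Z_a=\bigcup_{u\in\Z}\Pi_u\ \cup\ \bigcup_{y\in S_a}\Lambda_y .
\end{equation}
The first union is defined by $\xi_1\in\Z$ and $\xi_2=\xi_1^2$. The second is defined by $y\in S_a$ and the equation of the line. So $(Z_a)$ is a trigonometric family.

The \emph{flats} $\Pi_u$ are pairwise disjoint, and so are the \emph{lines} $\Lambda_y$. Together they form a locally finite closed cover of $Z_a$. A line with edge $(u,v)$ meets $\Pi_u$ and $\Pi_v$ in one point each, and meets no other flat.

\begin{lemma}\label{lem:graphset}
If $G_a\cong G_{a'}$, then $Z_a$ and $Z_{a'}$ are homeomorphic.
\end{lemma}

\begin{proof}
Let $\pi:G_a\to G_{a'}$ be an isomorphism. Every edge has a countably infinite set of preimages. So there is a bijection $\kappa:S_a\to S_{a'}$ sending points with edge $\{u,v\}$ to points with edge $\{\pi u,\pi v\}$. Both sets are closed and discrete, so by Lemma~\ref{lem:klee} this bijection extends to a homeomorphism $\bar\kappa$ of $\R^{2\nu}$.

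Map $\Pi_u$ to $\Pi_{\pi u}$ by $(o_u,y)\mapsto(o_{\pi u},\bar\kappa(y))$. If $y\in S_a$ has edge $(u,v)$, map $\Lambda_y$ to $\Lambda_{\kappa(y)}$ by the affine bijection taking $(o_u,y)$ to $(o_{\pi u},\kappa(y))$ and $(o_v,y)$ to $(o_{\pi v},\kappa(y))$. These maps agree on the intersections and define a bijection $Z_a\to Z_{a'}$. It is a homeomorphism because both covers are closed and locally finite.
\end{proof}

\subsection{Compact sets}\label{sec:compacta}

Fix $k$, and let $B=S^{2k+2}$. Embed $\R^{k+1}=\R^{k+1}\times\{0\}\subseteq\R^{2k+2}\subseteq B$ by stereographic projection, which takes rational points to rational points. Write each rational point of $B$ as $c'/c''$, where $(c',c'')$ is a primitive integer vector and $c''>0$. Apply Lemma~\ref{lem:code} to an enumeration of these vectors, and put
\begin{equation}\label{eq:compactset}
 Z_a=\{(\eta,x): x=(c',c'',\ldots)\in S_a,\ c''\eta=c'\}.
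\end{equation}
This is a trigonometric family of closed discrete sets. Let $D_a\subseteq B$ be the projection of $Z_a$. Every point of $D_a$ has infinitely many preimages in $Z_a$.

For a nonempty compact set $K\subseteq[0,1]^k$, using the maximum norm, define
\[
 D(K)=\{(p,2^{-j}): j\in\N,\ p\in2^{-j}\Z^k,\ \dist(p,K)<2^{-j}\}\subseteq\Q^{k+1}.
\]
There are finitely many points for each $j$. The set of accumulation points of $D(K)$ is exactly $K\times\{0\}$, which we identify with $K$. By Lemma~\ref{lem:code} there is a parameter $a(K)$ with $D_{a(K)}=D(K)$. Each digit of $a(K)$ is determined by an open condition on $K$, so the map $K\mapsto a(K)$ is Borel.

\begin{lemma}\label{lem:compactset}
Suppose $D_a=D(K)$ and $D_{a'}=D(K')$, where $K$ and $K'$ are homeomorphic. Then there is a homeomorphism $Z_a\to Z_{a'}$ covering a homeomorphism of $B$.
\end{lemma}

\begin{proof}
Let $h:K\to K'$ be a homeomorphism. We extend it to the closures of $D=D(K)$ and $D'=D(K')$ by the matching argument of \cite{Pelczynski}. For $p\in D$ let $n(p)$ be a nearest point of $K$, and define $n':D'\to K'$ likewise. Enumerate $D$ and $D'$. At an odd step $j$, match the first unmatched $p\in D$ with an unmatched point of $D'$ within $1/j$ of $h(n(p))$. At an even step $j$, match the first unmatched $p'\in D'$ with an unmatched point of $D$ within $1/j$ of $h^{-1}(n'(p'))$. This defines a bijection $h:D\to D'$.

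Let distinct points $p_i\in D$ converge to $p\in K$. The steps at which they are matched tend to infinity. Also $|p_i-n(p_i)|\to0$ and $|h(p_i)-n'(h(p_i))|\to0$. Along the points matched at odd steps, $h(p_i)\to h(p)$ directly. Along those matched at even steps, $h^{-1}(n'(h(p_i)))\to p$, which gives the same conclusion. So $h$ is a continuous bijection of the compact sets $\overline D$ and $\overline{D'}$.

By Lemma~\ref{lem:klee}, $h$ extends to a homeomorphism of $\R^{2k+2}$, and hence to a homeomorphism $h_0$ of $B$ with $h_0(D)=D'$. The fibers of $Z_a\to D$ and $Z_{a'}\to D'$ are countably infinite, so some bijection $Z_a\to Z_{a'}$ covers $h_0$. It is a homeomorphism because both sets are discrete.
\end{proof}

\section{The vector fields}\label{sec:fields}

In this section $(Z_a)$ is any trigonometric family, defined by a polynomial $F$ as in \eqref{eq:trig}.

\subsection{Construction and phase portrait}

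The phase space is $B\times\R^n\times\C^n\times\R\times\R$, with coordinates $(\eta,x,w,z,s)$. Let $Y$ be the polynomial vector field
\[
 \dot s=1+s^2,\qquad \dot w_j=4ix_jw_j,\qquad \dot\eta=0,\qquad\dot x=0,\qquad\dot z=0 .
\]
Define nonnegative polynomials
\[
 P_-=\bigl(z-|w-\one|^2\bigr)^2,\qquad P_+=\bigl(z+F(a,\eta,x,w)^2\bigr)^2 .
\]
Their derivatives $YP_\pm$ along $Y$ are polynomials that do not involve $s$. Since $B$ is bounded, there are positive integers $c,m$ such that
\[
 N=c\,(1+a^2+|x|^2+|w|^2+z^2)^m
 \qquad\text{satisfies}\qquad |YP_\pm|\leq N/2
\]
everywhere and for every $a$. Note that $YN=0$. Our family is
\begin{equation}\label{eq:V}
 V_a=(1-s^2)\,\bigl(N(1-s)+P_+\bigr)\,\bigl(N(1+s)+P_-\bigr)\,Y .
\end{equation}

To describe it, introduce coordinates $\omega\in\C^n$ by
\[
 w_j=\omega_j\exp\bigl(ix_j(4\arctan s+\pi)\bigr).
\]
Thus $w=\omega$ at $s=-1$, and $w_j=\omega_je^{2\pi ix_j}$ at $s=1$. This diffeomorphism identifies the phase space with $L\times\R$, where
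\[
 L=M\times\R,\qquad M=B\times\R^n\times\C^n,
\]
and $\ell=(\eta,x,\omega,z)\in L$. In the coordinates $(\ell,s)$ we have $Y=(1+s^2)\partial_s$. Define continuous nonnegative functions on $M$ by
\[
 \alpha=|\omega-\one|^2,\qquad
 \beta=F\bigl(a,\eta,x,(\omega_je^{2\pi ix_j})_j\bigr)^2 ,
\]
and define hypersurfaces in $L$ by
\[
 A_-=\{z=\alpha\},\qquad A_+=\{z=-\beta\}.
\]
Then $P_\pm(\ell,\pm1)=0$ exactly when $\ell\in A_\pm$. The set where both $\alpha$ and $\beta$ vanish is $Z_a\times\{\one\}$. Therefore
\begin{equation}\label{eq:intersection}
 A_-\cap A_+=Z_a\times\{\one\}\times\{0\}.
\end{equation}

\begin{lemma}\label{lem:portrait}
We have $V_a=b(\ell,s)\,\partial_s$ for a smooth function $b$, and there are continuous functions $s_-\leq-1$ and $s_+\geq1$ on $L$ with the following properties.
\begin{enumerate}
\item The zeros of $b(\ell,\cdot)$ are $s_-(\ell)$, $-1$, $1$ and $s_+(\ell)$.
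\item We have $s_\pm(\ell)=\pm1$ exactly when $\ell\in A_\pm$.
\item The function $b(\ell,\cdot)$ is negative on $(s_-,-1)$ and $(1,s_+)$, and positive on $(-\infty,s_-)$, $(-1,1)$ and $(s_+,\infty)$.
\item For $\ell$ in a compact set, $b(\ell,s)\geq s^2$ whenever $|s|$ is large enough.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\phi_\pm=1\mp s+P_\pm/N$, so that $b=(1-s^4)N^2\phi_+\phi_-$. The function $N$ does not depend on $s$, and $|\partial_sP_\pm|=|YP_\pm|/(1+s^2)\leq N/2$. Hence
\[
 \partial_s\phi_+\leq-\tfrac12,\qquad \partial_s\phi_-\geq\tfrac12 .
\]
So $\phi_\pm(\ell,\cdot)$ has a unique zero $s_\pm(\ell)$, which is continuous in $\ell$ by the implicit function theorem. Since $\phi_\pm(\ell,\pm1)=P_\pm(\ell,\pm1)/N\geq0$, we have $\pm s_\pm\geq1$, with equality exactly on $A_\pm$. The signs of $b$ are read from its factors. The last assertion follows from $|\phi_\pm|\geq|s-s_\pm|/2$ and $N\geq1$.
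\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[>=stealth]
\draw (-5,1.5)--(5,1.5);
\foreach \x/\t in {-3.4/s_-,-1.8/-1,1.8/1,3.4/s_+}
 {\fill (\x,1.5) circle (2pt); \node[below] at (\x,1.4) {$\t$};}
\draw[->,thick] (-4.5,1.5)--(-4.1,1.5);
\draw[->,thick] (-2.4,1.5)--(-2.8,1.5);
\draw[->,thick] (-0.2,1.5)--(0.2,1.5);
\draw[->,thick] (2.8,1.5)--(2.4,1.5);
\draw[->,thick] (4.1,1.5)--(4.5,1.5);
\node[right] at (5.2,1.5) {$\ell\notin A_-\cup A_+$};
\draw (-5,0)--(5,0);
\foreach \x/\t in {-1.8/-1,1.8/1}
 {\fill (\x,0) circle (2pt); \node[below] at (\x,-0.1) {$\t$};}
\draw[->,thick] (-3.6,0)--(-3.2,0);
\draw[->,thick] (-0.2,0)--(0.2,0);
\draw[->,thick] (3.2,0)--(3.6,0);
\node[right] at (5.2,0) {$\ell\in A_-\cap A_+$};
\end{tikzpicture}
\caption{The field $V_a$ on the line $\{\ell\}\times\R$. The lines of the lower kind are parametrized by $Z_a$.}
\label{fig:line}
\end{figure}

\subsection{The isomorphic case: a conjugacy}

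\begin{proposition}\label{prop:conjugacy}
Suppose some homeomorphism $Z_a\to Z_{a'}$ covers a homeomorphism $h_0$ of $B$. Then $V_a$ and $V_{a'}$ are topologically conjugate, and so are $\widehat V_a$ and $\widehat V_{a'}$.
\end{proposition}

\begin{proof}
Primes denote the objects associated with $a'$.

\emph{Matching the lines.} Apply Lemma~\ref{lem:klee}, using the real part of $\omega-\one$ as the spare coordinates and fixing its imaginary part. We obtain a homeomorphism $h$ of $M$ that covers $h_0$ and sends $Z_a\times\{\one\}$ onto $Z_{a'}\times\{\one\}$. So for $\mu\in M$, the interval $[-\beta(\mu),\alpha(\mu)]$ is a single point exactly when $[-\beta'(h\mu),\alpha'(h\mu)]$ is.

Let $\theta_\mu$ be the increasing bijection of $\R$ that maps the first interval affinely onto the second and is a translation on each complementary ray. The value $\theta_\mu(z)$ is continuous in $\mu$ at $\mu_0$ whenever $z\notin\{-\beta(\mu_0),\alpha(\mu_0)\}$. By Lemma~\ref{lem:monotone},
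\[
 g(\mu,z)=(h\mu,\theta_\mu(z))
\]
is a homeomorphism of $L$. It covers $h_0$, and $g(A_\pm)=A'_\pm$.

\emph{Matching time on each line.} The set $\{b\neq0\}$ is the union of five open regions, given by the five intervals in Lemma~\ref{lem:portrait}(3). On each region define
\[
 t(\ell,s)=\int_{\sigma(\ell)}^s\frac{du}{b(\ell,u)} .
\]
For the three bounded intervals, $\sigma(\ell)$ is the midpoint. For the two unbounded intervals, $\sigma(\ell)$ is the infinite endpoint. In the latter case the integral converges locally uniformly, by Lemma~\ref{lem:portrait}(4). Thus $t$ is continuous on each region, is strictly monotone in $s$, and increases at unit speed along the flow.

Since $b$ is smooth, the integral diverges at every zero of $b$. So $t(\ell,\cdot)$ maps each nonempty bounded interval onto $\R$, the interval $(-\infty,s_-)$ onto $(0,\infty)$, and the interval $(s_+,\infty)$ onto $(-\infty,0)$. The same holds for the corresponding function $t'$ of $V_{a'}$.

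Because $g(A_\pm)=A_\pm'$, an interval over $\ell$ is empty exactly when the corresponding interval over $g\ell$ is empty. The signs of $b$ and $b'$ on corresponding intervals agree. Hence there is an increasing bijection $\Theta_\ell$ of $\R$ that sends $s_-(\ell),-1,1,s_+(\ell)$ to $s'_-(g\ell),-1,1,s'_+(g\ell)$ and satisfies
\[
 t'(g\ell,\Theta_\ell(s))=t(\ell,s)
\]
on each of the five intervals. If $b(\ell_0,s)\neq0$, this equation and the strict monotonicity of $t'$ show that $\Theta_\ell(s)$ is continuous in $\ell$ at $\ell_0$. By Lemma~\ref{lem:monotone},
\[
 H(\ell,s)=(g\ell,\Theta_\ell(s))
\]
is a homeomorphism. It matches the zeros and preserves the time coordinates, so it is a conjugacy from $V_a$ to $V_{a'}$.

\emph{The compactified fields.} Replace $b$ and $b'$ by their products with the positive factor $(1-p_0)^m$ of Section~\ref{sec:compact}. The compactified flows are complete and fix $B\times\{\infty\}$, so the integrals now also diverge at $s=\pm\infty$. Take $\sigma(\ell)=s_\pm(\ell)\pm1$ on the unbounded intervals. Then $t$ and $t'$ map every nonempty interval onto $\R$, and the same construction gives a conjugacy $H$ away from $B\times\{\infty\}$. As $H$ is a homeomorphism, it is proper. Since it covers $h_0$ and $B$ is compact, it extends to a homeomorphism of the compactification by $(\eta,\infty)\mapsto(h_0\eta,\infty)$. The extension is a conjugacy.
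\end{proof}

\subsection{Removing the zeros}\label{sec:product}

Let $B$ be a point, let $Z_a$ be the set \eqref{eq:graphset}, and let $V_a$ be the resulting family on $\R^{3n+2}$. For any $l\geq1$, let $R$ be the field on $\C\times\R^l$ given by
\[
 \dot\zeta=i\zeta,\qquad \dot r_1=|\zeta|^2-1,\qquad \dot r_2=\cdots=\dot r_l=0 .
\]
It has no zeros. The orbits in the cylinder $C=\{|\zeta|=1\}=S^1\times\R^l$ are circles, and all other orbits are unbounded. Put
\[
 X_a=V_a\times R .
\]
This is a family of nowhere vanishing fields on $\R^d$, where $d=3n+4+l$. If $G_a\cong G_{a'}$, then Lemma~\ref{lem:graphset} and Proposition~\ref{prop:conjugacy} give a conjugacy $H$ from $V_a$ to $V_{a'}$. Then $H\times\id$ conjugates $X_a$ to $X_{a'}$. This is the first assertion of Theorem~\ref{thm:graphs}.

\section{The dynamical obstruction}\label{sec:obstruction}

For a smooth vector field $X$, define three subsets of its phase space.
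\begin{itemize}
\item $\Cp(X)$ is the union of the zeros and the periodic orbits.
\item $\Br(X)$ is the set of \emph{branch points} of $\Cp(X)$, meaning points with no open neighborhood in $\Cp(X)$ homeomorphic to a Euclidean space.
\item $\Gamma(X)$ is the union of the orbits $O\not\subseteq\Cp(X)$ such that $\overline O$ is compact and $\overline O\setminus O\subseteq\Br(X)$.
\end{itemize}
Any topological equivalence preserves all three sets.

\begin{lemma}\label{lem:gamma}
For the family \eqref{eq:V},
\[
 \Br(V_a)=(A_-\times\{-1\})\cup(A_+\times\{1\}),\qquad
 \Gamma(V_a)=(A_-\cap A_+)\times(-1,1).
\]
For the family $X_a=V_a\times R$, each of the three sets is the product of the corresponding set for $V_a$ with $C$.
\end{lemma}

\begin{proof}
The field $V_a$ has no periodic orbits. So $\Cp(V_a)$ is the union of the graphs of the four functions $s_-,-1,1,s_+$ on $L$. Away from the set claimed to be $\Br(V_a)$, it is locally a single graph, and hence a manifold of dimension $\dim L$.

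Let $\ell\in A_+$, and suppose $\Cp(V_a)$ is a manifold near $(\ell,1)$. Since $A_+$ is nowhere dense, this manifold has dimension $\dim L$. By invariance of domain, $L\times\{1\}$ is then a neighborhood of $(\ell,1)$ in $\Cp(V_a)$. But the points $(\ell',s_+(\ell'))$ with $\ell'\notin A_+$ lie outside $L\times\{1\}$ and accumulate at $(\ell,1)$, a contradiction. The same argument applies to $A_-$.

The nonconstant orbits with compact closure are the bounded intervals of Lemma~\ref{lem:portrait}. An interval $(1,s_+)$ or $(s_-,-1)$ is nonempty only when its endpoints are not branch points. The interval $(-1,1)$ over $\ell$ joins two branch points exactly when $\ell\in A_-\cap A_+$.

An orbit of $X_a$ with compact closure lies in the product of an orbit of $V_a$ having compact closure with a circle in $C$. If the first factor is a zero, the orbit is periodic. Otherwise its closure is obtained by adding the two circles over the endpoints of the interval. Thus $\Cp(X_a)=\Cp(V_a)\times C$, and the preceding arguments apply unchanged after multiplying by the manifold $C$.
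\end{proof}

\subsection{Recovering a graph near infinity}

\begin{lemma}\label{lem:recover}
If $X_a$ and $X_{a'}$ are equivalent at infinity, then $G_a\cong G_{a'}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gamma} and \eqref{eq:intersection}, we may identify
\[
 \Gamma:=\Gamma(X_a)=Z_a\times(-1,1)\times S^1\times\R^l ,
\]
with coordinates $(x,s,\zeta,r)$. A subset of $\Gamma$ is bounded in $\R^d$ exactly when $(x,r)$ is bounded on it. Write $\widetilde\Pi_u$ and $\widetilde\Lambda_y$ for the parts of $\Gamma$ lying over the flat $\Pi_u$ and the line $\Lambda_y$.

Let $U\subseteq\R^d$ be the complement of a compact set, and put $\Gamma_U=\Gamma(X_a|_U)$. We will reconstruct $G_a$ from the topological space $\Gamma_U$ and the collection of its bounded subsets. An equivalence at infinity preserves these data, so this proves the lemma.

The set $\Cp(X_a|_U)$ is the union of the periodic orbits contained in $U$. It is open in $\Cp(X_a)$, so its branch points are those of $\Cp(X_a)$ that lie in it. An orbit of $X_a|_U$ with compact closure in $U$ is a full orbit of $X_a$. Hence $\Gamma_U$ consists of the points of $\Gamma$ whose orbit closure lies in $U$.

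This set is open in $\Gamma$. Indeed, choose a compact time interval outside of which the $s$-coordinate of a given orbit is very close to $\pm1$. Nearby orbits in $\Gamma$ stay close to the given orbit during that interval. Outside it they stay close to its limit circles, because $s$ is monotone and $(x,r)$ is constant. The constancy of $(x,r)$ on orbit closures also gives $\rho>0$ such that
\begin{equation}\label{eq:far}
 \{(x,s,\zeta,r)\in\Gamma:|x|^2+|r|^2>\rho^2\}\subseteq\Gamma_U .
\end{equation}

Let $\Gamma_1$ be the set of points of $\Gamma_U$ that have an open neighborhood homeomorphic to $\R^{l+3}$, and let $\Gamma_0=\Gamma_U\setminus\Gamma_1$. A point lying over no flat belongs to $\Gamma_1$, since $Z_a$ is locally a line there. The manifold $\widetilde\Pi_u$ has dimension $2\nu+l+2>l+3$, so by invariance of domain none of its points belongs to $\Gamma_1$. Thus $\Gamma_0=\Gamma_U\cap\bigcup_u\widetilde\Pi_u$.

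Each component of $\Gamma_0$ lies in one $\widetilde\Pi_u$. Write points of $\Pi_u$ as $(o_u,y)$. The part of $\widetilde\Pi_u$ where $|y|^2+|r|^2>\rho^2$ is connected, lies in $\Gamma_U$ by \eqref{eq:far}, and has bounded complement in $\widetilde\Pi_u$. So $\widetilde\Pi_u$ contains exactly one unbounded component $\Pi_u^\infty$ of $\Gamma_0$. This recovers the vertices.

We claim that distinct vertices $u,v$ are adjacent exactly when some component of $\Gamma_1$ has closure meeting both $\Pi_u^\infty$ and $\Pi_v^\infty$. Every component of $\Gamma_1$ lies in a single $\widetilde\Lambda_y$. This closed set meets only the two sets $\widetilde\Pi_t$ for which $t$ is an endpoint of the edge of $y$. So the condition implies adjacency.

Conversely, an edge $\{u,v\}$ has infinitely many preimages in the closed discrete set $S_a$, so one of them, say $y$, has $|y|>\rho$. Then $\widetilde\Lambda_y\subseteq\Gamma_U$. The part of $\widetilde\Lambda_y$ over the open segment between $(o_u,y)$ and $(o_v,y)$ is a component of $\Gamma_1$ whose closure meets $\Pi_u^\infty$ and $\Pi_v^\infty$. This recovers the edges.
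\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
The family and the first assertion are given in Section~\ref{sec:product}; varying $l$ gives every sufficiently large $d$. The second assertion is Lemma~\ref{lem:recover}. The third was noted in Section~\ref{sec:graphs}.
\end{proof}

\subsection{Recovering a compact set}

Now let $B=S^{2k+2}$, let $Z_a$ be the set \eqref{eq:compactset}, and let $V_a$ be the corresponding family \eqref{eq:V}. Put $T_a=\widehat V_a$. This is a family on $B\times S^d$, where $d=3n+2$.

\begin{lemma}\label{lem:recover2}
If $T_a$ and $T_{a'}$ are topologically equivalent, or their time-one maps are topologically conjugate, then $\overline{D_a}$ and $\overline{D_{a'}}$ are homeomorphic.
\end{lemma}

\begin{proof}
The field $T_a$ has no periodic orbits, and each orbit converges to a zero in both directions of time. So $\Cp(T_a)$ is the fixed point set of the time-one map. Likewise $\Gamma(T_a)$ is the set of nonfixed points whose forward and backward iterates converge to points of $\Br(T_a)$. Thus, under either hypothesis, a homeomorphism of $B\times S^d$ takes $\Gamma(T_a)$ onto $\Gamma(T_{a'})$.

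Away from $B\times\{\infty\}$, the branch points of $T_a$ are those of $V_a$. Hence $\Gamma(T_a)$ consists of $\Gamma(V_a)$ and possibly some orbits with one endpoint at infinity. These additional orbits lie in $\{|s|>1\}$. They are the intervals $(1,\infty)$ over $A_+$ and $(-\infty,-1)$ over $A_-$, for those $\eta$ at which $(\eta,\infty)$ is a branch point. For each such $\eta$ they form manifolds of dimension $3n+1\geq2$. On the other hand, $\Gamma(V_a)\cong Z_a\times(-1,1)$ and $Z_a$ is discrete. So $\Gamma(V_a)$ is exactly the set of points of $\Gamma(T_a)$ having an open neighborhood in $\Gamma(T_a)$ homeomorphic to $\R$. Its components are the arcs indexed by the points of $Z_a$.

Let $\Omega$ be the set of points of $B\times S^d$ all of whose neighborhoods meet infinitely many of these arcs. The description above shows that $\Omega$ is preserved by the homeomorphism. The coordinates $(\eta,x)$ are constant on each arc, and only finitely many points of $Z_a$ have $x$ in any given bounded set. So $\Omega$ consists of the points $(\eta,\infty)$ such that every neighborhood of $\eta$ contains the projections of infinitely many points of $Z_a$. Since every point of $D_a$ has infinitely many preimages, $\Omega=\overline{D_a}\times\{\infty\}$.
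\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compacta}]
We prove the equivalences for any parameters with $D_a=D(K)$ and $D_{a'}=D(K')$. Lemma~\ref{lem:compactset} and Proposition~\ref{prop:conjugacy} show that (1) implies (2). Clearly (2) implies (3) and (4). By Lemma~\ref{lem:recover2}, either of the last two conditions makes $\overline{D(K)}$ and $\overline{D(K')}$ homeomorphic. Their sets of nonisolated points are $K$ and $K'$, so (1) follows.
\end{proof}

\begin{remark}
No chaos is involved. Every orbit of $T_a$ converges to a zero, so these flows have zero topological entropy. The complexity comes from how the connecting orbits are arranged.
\end{remark}

\section{Consequences for computability and classification}\label{sec:consequences}

We first record the upper bound.

\begin{lemma}\label{lem:upper}
Topological conjugacy, topological equivalence and local equivalence of polynomial vector fields, on Euclidean spaces or products of spheres, are $\Sigma^1_1$ relations in the coefficients.
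\end{lemma}

\begin{proof}
Code a homeomorphism $H$ and its inverse by their values on a computable dense set, together with moduli of continuity on closed rational balls. Being such a code is an arithmetical condition. The local flows $\varphi,\varphi'$ of the two fields are computable from the coefficients on their effectively open domains.

The map $H$ is a conjugacy exactly when $H\varphi_t=\varphi'_tH$ wherever both sides are defined. This can be tested on a dense set.

The map $H$ is an equivalence exactly when the following condition holds for $H$, and also for $H^{-1}$ with the two fields exchanged. For every closed rational ball $K$ free of zeros and every sufficiently small rational $\epsilon>0$, there is a rational $\delta>0$ such that
\[
 H\varphi_t(y)\in\varphi'_{[0,\epsilon]}(Hy)\qquad\text{for all }(t,y)\in[0,\delta]\times K .
\]
The condition is necessary because $H$ is uniformly continuous near $K$, and an orbit segment of small diameter near the zero-free compact set $H(K)$ has short duration. It is sufficient because it says that $H$ and $H^{-1}$ locally move forward along orbits. The real quantifiers range over compact sets, so the condition is arithmetical.

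For local equivalence, restrict $H$ to a small rational ball about $0$ and use the same condition. In each case the relation asserts the existence of a code satisfying an arithmetical condition.
\end{proof}

We use the following known results. Isomorphism of countable graphs is complete analytic \cite{FS}. Isomorphism of computable graphs, and of computable Boolean algebras, is $\Sigma^1_1$-complete; for graphs, one of the two may be taken to be a fixed graph coding the Harrison order \cite{GK}. Moreover, every $\Sigma^1_1$ equivalence relation on $\N$ is computably reducible to isomorphism of computable graphs \cite{FFHKMM}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Use the family $(X_a)$ for the first two relations, $(\widehat X_a)$ for the third, and $(X_a^\iota)$ for the fourth. Since $X_a$ has no zeros, the only zero of $\widehat X_a$ is $\infty$, and the only zero of $X_a^\iota$ is $0$. So an equivalence between $\widehat X_a$ and $\widehat X_{a'}$ restricts to an equivalence between $X_a$ and $X_{a'}$. Conversely, an equivalence on $\R^d$ extends to the one-point compactification. Local equivalence of $X_a^\iota$ and $X_{a'}^\iota$ is equivalence of $X_a$ and $X_{a'}$ at infinity.

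By Theorem~\ref{thm:graphs}, each of the four relations therefore holds between the parameters $a$ and $a'$ exactly when $G_a\cong G_{a'}$. The third assertion of that theorem and the results just quoted give hardness, for integer and for real parameters. Lemma~\ref{lem:upper} gives the upper bounds.
\end{proof}

The same reduction shows that each of the four relations is universal among the $\Sigma^1_1$ equivalence relations on $\N$. It also shows that a conjugacy may exist although none can be described effectively, even by transfinite iteration of the Turing jump.

\begin{corollary}\label{cor:hyp}
There are two topologically conjugate polynomial vector fields on $\R^d$, with integer coefficients, that admit no hyperarithmetical topological equivalence.
\end{corollary}

\begin{proof}
The class $\Pi^1_1$ is closed under existential quantification over hyperarithmetical reals \cite{Sacks}. If every conjugate pair $X_a,X_{a'}$ with $a,a'\in\Z$ admitted a hyperarithmetical equivalence, the $\Sigma^1_1$-complete set of these pairs would thus be $\Pi^1_1$. This is impossible.
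\end{proof}

Conjugacy is equally hard on a compact phase space.

\begin{corollary}\label{cor:compact}
For some $d$, topological conjugacy is $\Sigma^1_1$-complete for polynomial vector fields with integer coefficients on $S^4\times S^d$, already within one family.
\end{corollary}

\begin{proof}
Take $k=1$ in Theorem~\ref{thm:compacta}. The Stone space of a computable Boolean algebra is, uniformly, the set of paths through a decidable binary tree without dead ends. Embed it as a subset $K$ of the middle-thirds Cantor set. The function $\dist(\cdot,K)$ is computable, so $D(K)$ is recursively enumerable. Lemma~\ref{lem:code} lets us compute an integer $a$ with $D_a=D(K)$. The proof of Theorem~\ref{thm:compacta} applies to this parameter. By Stone duality, we have reduced isomorphism of computable Boolean algebras to conjugacy in the family $(T_a)$.
\end{proof}

An equivalence relation is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of countable structures in a countable language. Homeomorphism of compact subsets of $[0,1]^k$ is not classifiable in this sense for $k\geq3$ \cite{Hjorth,ChangGao}. Theorem~\ref{thm:compacta} therefore gives the following.

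\begin{corollary}\label{cor:turbulent}
There is a one-parameter family of polynomial vector fields on a product of two spheres in which neither topological conjugacy nor topological equivalence is classifiable by countable structures. The same holds for topological conjugacy of their time-one maps, which form a real-analytic one-parameter family of diffeomorphisms.
\end{corollary}

Our dimension depends on the number of unknowns in a universal Diophantine equation, and we have not tried to minimize it.

\begin{question}
What is the least $d$ for which topological equivalence of polynomial vector fields on $\R^d$ is not Borel? Is it $3$?
\end{question}

The time-one maps above are analytic but not polynomial. The proof uses continuous time to obtain an exact trigonometric transition between the two hyperplanes of zeros.

\begin{question}
Is topological conjugacy $\Sigma^1_1$-complete for polynomial automorphisms of $\R^d$ with integer coefficients, when $d$ is large?
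\end{question}

\end{document}
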